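\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sL}{\mathscr L}\newcommand{\sK}{\mathscr K}
\newcommand{\sS}{\mathscr S}\newcommand{\A}{\mathbf A}\newcommand{\bc}{\mathbf c}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}\newcommand{\wt}{\widetilde}
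\newcommand{\U}{\mathrm U}\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Den}{Den}\DeclareMathOperator{\GL}{GL}

\title[Higher Siegel--Weil formula for arbitrary quadratic extensions]{Higher Siegel--Weil formula for unitary groups:\\ singular terms for arbitrary quadratic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F'/F$ be a separable quadratic extension of global function fields. It may be ramified, and the characteristic may be $2$. We express the $r^{\rm th}$ central derivative of every Fourier coefficient of the spherical Siegel Eisenstein series on $\U(n,n)$ as the degree of a special $0$-cycle on a smooth stack of Hermitian shtukas with $r$ legs. The degree is the ordinary one whenever the cycle is proper, as it is in corank at most one, and is regularized otherwise. In odd characteristic we deduce a formula with level structure.
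\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The arithmetic Siegel--Weil formula of Kudla--Rapoport \cite{KR} and Li--Zhang \cite{LZ} computes degrees of special cycles on unitary Shimura varieties by first derivatives of Eisenstein series. Over a function field, derivatives of every order have such a meaning. Feng--Yun--Zhang \cite{FYZ1} established this for the non-singular Fourier coefficients, and Feng--Howard--Mkrtchyan \cite{FHM} for those of corank one. Both papers concern an everywhere unramified quadratic extension in odd characteristic.

Here we remove the restrictions on the ramification, the characteristic and the corank together.

\subsection{The higher Siegel--Weil formula}

Let $X$ be a smooth, projective, geometrically connected curve over $k=\mathbf F_q$, of any characteristic $p$, with function field $F$. Let $F'/F$ be a separable quadratic field extension, with quadratic character $\eta$. Let $\nu\colon X'\to X$ be the corresponding cover of smooth curves, and $\sigma$ its involution. Fix $n\ge1$ and an unramified Hecke character $\chi$ of $F'$ with $\chi|_{\A_F^\times}=\eta^n$. If $\nu$ is ramified, this forces $n$ to be even. For odd rank in that case, see \S\ref{ss:level}.

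A \emph{Hermitian form} $a$ on a vector bundle $\cE$ over $X'$ is a Hermitian pairing $h_a$, valued in $\omega_{X'}$, such that $h_a(e,e)\in\omega_X$ for all $e$. The last condition is automatic unless $\nu$ is wildly ramified. The \emph{corank} of $a$ is the rank of its radical $\ker a$.

In \S\ref{s:cycles} we define a smooth stack $\Sht^r_{\U(n)}$ of dimension $rn$, whose legs may lie anywhere on $X'$. For $\cE$ of rank $m\le n$ we define a special cycle $\cZ^r_\cE(a)$, finite over $\Sht^r_{\U(n)}$, with a virtual class of dimension $r(n-m)$. For \'etale $\nu$ and odd $p$ these are the objects of \cite{FYZ1,FYZ2}. We use the following notation.
\begin{itemize}
\item Put $\gamma=\frac12\deg\omega_{X'}$, $\ \rho=\gamma-\deg\omega_X$, $\ \beta_m=\frac12m(m\gamma-\rho)$, and $d(\cE)=m\gamma-\deg\cE$.
\item Put $\sL_n(s)=\prod_{i=1}^nL(2s+i,\eta^i)$, where $L(s,\eta^i)=\zeta_F(s)$ for even $i$.
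\item Let $E_{(\cE,a)}(s,\chi)_m$ be the Fourier coefficient of the spherical Siegel Eisenstein series on $\U(m,m)$ (see \S\ref{ss:eis}). We normalize it as
\begin{equation}\label{eq:norm}
\wt E(\cE,a;s)=\frac{q^{\beta_n+ns\gamma-\frac n2\deg\cE}}{\chi(\det\cE)}\,\sL_n(s)\,E_{(\cE,a)}\big(s+\tfrac{n-m}2,\chi\big)_m .
\end{equation}
\item Write $\partial^rf=(\log q)^{-r}\frac{d^r}{ds^r}\big|_{s=0}f(s)$.
\end{itemize}

\begin{thm}[Higher Siegel--Weil formula]\label{thm:main}
Let $a$ be any Hermitian form on a vector bundle $\cE$ of rank $n$, and let $r\ge0$.
\begin{enumerate}
\item If $a$ has corank at most one, then $\cZ^r_\cE(a)$ is proper over $k$.
\item If $\cZ^r_\cE(a)$ is proper, whatever the corank, then
\[
\deg\,[\cZ^r_\cE(a)]^{\vir}=\partial^r\wt E(\cE,a;s).
\]
\item In all cases the regularized degree of Definition \ref{def:reg} exists, and
\[
\widehat{\deg}\,[\cZ^r_\cE(a)]^{\vir}=\partial^r\wt E(\cE,a;s).
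\]
\end{enumerate}
\end{thm}

If $\nu$ is \'etale, then $\rho=0$ and $\beta_n-\frac n2\deg\cE=\frac n2d(\cE)$. So the main theorem of \cite{FHM} is contained in the case where $\nu$ is \'etale, $p$ is odd, and $a$ has corank one.

We now explain the regularization. The stack $\cZ^r_\cE(a)$ classifies maps from $\cE$ to a shtuka. Let $\cZ^r_\cE(a)^\circ$ be the locus of injective maps. Sorting maps by their kernel gives
\begin{equation}\label{eq:decomp}
\cZ^r_\cE(a)=\bigsqcup_{\cK\subset\ker a}\cZ^r_{\cE/\cK}(a)^\circ,\qquad
[\cZ^r_\cE(a)]^{\vir}=\sum_{\cK\subset\ker a}\bc(\cK)\cap[\cZ^r_{\cE/\cK}(a)^\circ]^{\vir}.
\end{equation}
Here $\cK$ runs over subbundles, and $\bc(\cK)$ is the tautological Chern class \eqref{eq:taut}. So the problem is to integrate tautological classes over the injective loci. On any quasi-compact open substack, the tautological class of a line bundle of degree $N\gg0$ equals $q^{-nN}$ times a sum of special cycles (Proposition \ref{prop:frob}). This suggests the following definition.

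\begin{defn}\label{def:vol}
We define the \emph{volume polynomial} $\vol^r_{\cE,a}(x)$ by descending induction on $m=\rk\cE$. If $m=n$, the stack $\cZ^r_\cE(a)^\circ$ is proper, and $\vol^r_{\cE,a}$ is the constant $\deg[\cZ^r_\cE(a)^\circ]^{\vir}$. If $m<n$, it is the polynomial, unique if it exists, such that
\[
q^{-nN}\sum_{\wt a}\vol^r_{\cE\oplus\cD,\wt a}(0)=\vol^r_{\cE,a}(N)+o(1)\qquad(N\to\infty).
\]
Here $\cD$ is any line bundle of degree $-N$, and $\wt a$ runs over the Hermitian forms on $\cE\oplus\cD$ extending $a$.
\end{defn}

Our second result computes these polynomials. Let $W(\cE,a;s)$ be the contribution of the open Bruhat cell to $\wt E(\cE,a;s)$. It is the Euler product \eqref{eq:W}, and it equals $\wt E(\cE,a;s)$ when $a$ is non-singular.

\begin{thm}\label{thm:vol}
Suppose $\cE$ has rank $m<n$.
\begin{enumerate}
\item The polynomial $\vol^r_{\cE,a}$ exists. It is zero if $a$ has corank greater than $n-m$. Otherwise
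\[
\vol^r_{\cE,a}(x)=\partial^r\big(q^{sx}W(\cE,a;s)+q^{-sx}W(\cE,a;-s)\big),
\]
and the function in parentheses is holomorphic at $s=0$.
\item If $\cZ^r_\cE(a)^\circ$ is proper, then for every vector bundle $\cK$ of rank $n-m$,
\[
\deg\big(\bc(\cK)\cap[\cZ^r_\cE(a)^\circ]^{\vir}\big)=\vol^r_{\cE,a}(\deg\cK).
\]
\end{enumerate}
\end{thm}

For $m=n-1$ and non-singular $a$, this extends the off-center formula of \cite{FHM}.

\begin{defn}\label{def:reg}
Let $\cE$ have rank $n$ and let $a$ have corank $c$. Put $\epsilon_\cK=\frac12$ if $2\rk\cK=c>0$, and $\epsilon_\cK=1$ otherwise. The \emph{regularized degree} $\widehat{\deg}\,[\cZ^r_\cE(a)]^{\vir}$ is the value at $z=0$ of the analytic continuation of
\begin{equation}\label{eq:reg}
\sum_{\cK\subset\ker a}\epsilon_\cK\,\vol^r_{\cE/\cK,a}(\deg\cK)\,q^{z\deg\cK}\qquad(\operatorname{Re}z\gg0).
\end{equation}
\end{defn}

\begin{remark}
Both definitions use only degrees of proper $0$-cycles. The weight $\frac12$ is part of our choice of regularization. It plays no role in odd corank, in Theorem \ref{thm:main}(2), or in Theorem \ref{thm:vol}. We do not prove a general comparison with regularizations by cohomological traces.
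\end{remark}

\subsection{Applications}

Taking $m=0$ in Theorem \ref{thm:vol} gives the volume of $\Sht^r_{\U(n)}$ itself. For even $r$ it is
\[
2q^{\beta_n}\,\partial^r\big(q^{s(x+n\gamma)}\sL_n(s)\big).
\]
For \'etale covers, Feng--Yun--Zhang \cite{FYZ3} obtained a formula of this form, with a different normalization of the tautological classes, using traces on the cohomology of $\Bun_{\U(n)}$.

For odd $p$, Theorem \ref{thm:main} also implies a formula for all Fourier coefficients at the level defined by an arbitrary integral Hermitian lattice of any rank (Theorem \ref{thm:level}). This includes the principal congruence levels.

\subsection{Related results}

Over number fields, Chen \cite{Chen} proved the corank one formula by taking local limits of non-singular terms. We borrow from him the principle that singular terms are limits of non-singular ones, although our limit is a global average. Chen--Zhu \cite{CZ} treat all Fourier coefficients on a product of modular curves. At ramified places, our lattices are the analogues of those underlying the exotic smooth models used by Li--Liu \cite{LL}. Mkrtchyan \cite{Mkr} proves a non-singular formula for symplectic shtukas.

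From \cite{YZ,FYZ1} we take the method of computing degrees by traces on a Hitchin fibration. From \cite{FYZ2} we take the derived special cycles and the decomposition \eqref{eq:decomp}. From \cite{FHM} we take the complementary line trick, which is credited there to Yun. In the \'etale case, Proposition \ref{prop:frob} is a relation predicted by the Modularity Conjecture of \cite{FYZ2}.

\subsection{Outline of the strategy}

We first treat non-singular $a$. The degree is then a weighted Frobenius trace on intersection complexes (\S\S\ref{s:hitchin}--\ref{s:cycles}). In \cite{FYZ1} the stalks of these complexes are matched with explicit local densities. At ramified places we avoid any such calculation. Instead we show in \S\ref{s:geom} that the coefficients of the Siegel series satisfy a support theorem of their own. The two sides then need to be compared only when the discriminant is multiplicity-free.

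The singular terms require no further sheaf theory. Proposition \ref{prop:frob} trades a tautological class for an average of special cycles. Proposition \ref{prop:avg} is its analytic counterpart, an exact formula for the same average of Fourier coefficients. We combine the two in \S\ref{s:main}.

\subsection{Notation and conventions}

Degrees are taken over $k$, and Chow groups have rational coefficients. For a vector bundle $\cE$ on $X'$ we put
\[
\cE^\dagger=\sigma^*\mathcal Hom(\cE,\cO_{X'}),\qquad \cE^\sharp=\cE^\dagger\otimes\omega_{X'}.
\]
An \emph{overlattice} of $\cE$ is a vector bundle $\cE'\supset\cE$ of the same rank. In families we require $\cE'/\cE$ to be flat over the base. We write $X_i$ for the scheme of effective divisors of degree $i$, and ${}^\tau$ for the Frobenius twist. We fix a nontrivial character $\psi$ of $k$, a prime $\ell\ne p$, and an isomorphism $\Ql\cong\mathbf C$.

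\section{Geometry of Hitchin spaces}\label{s:hitchin}

\subsection{Hermitian forms in families}

Let $\cE$ be a vector bundle of rank $m$ on $X'_S$. Let $\cN(\cE)\subset\nu_*(\cE\otimes\sigma^*\cE)$ be the $\cO_{X_S}$-submodule generated by the tensors $e\otimes\bar e$. In a local basis it consists of the matrices with $\xi_{ji}=\bar\xi_{ij}$ and $\xi_{ii}\in\cO_{X_S}$, which we call \emph{Hermitian matrices}. So it is a subbundle of rank $m^2$, and its sections are maps $\cE^\dagger\to\cE$. Over a field, filtering $\cE$ by line bundles gives
\begin{equation}\label{eq:RR}
h^0(\cN(\cE))-h^1(\cN(\cE))=m\deg\cE-\beta_m .
\end{equation}

A \emph{Hermitian form} on $\cE$ is a linear map $a\colon\cN(\cE)\to\omega_X$. It is determined by the values $a(e)=a(e\otimes\bar e)$. Since $\nu_*\omega_{X'}=\mathcal Hom(\nu_*\cO_{X'},\omega_X)$, there is a unique sesquilinear pairing $h_a$, valued in $\omega_{X'}$, with
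\[
\Tr h_a(e,f)=a(e\otimes\bar f+f\otimes\bar e).
\]
It satisfies $h_a(e,e)=\nu^*a(e)$, so over $k$ we recover the definition in the introduction. We also view $h_a$ as a map $\cE\to\cE^\sharp$. We call $a$ \emph{non-singular} if this map is fiberwise injective, and \emph{self-dual} if it is an isomorphism. An overlattice is \emph{integral} if $a$ extends to it.

The map $\nu^*\omega_X\to\omega_{X'}$ vanishes at each ramification point. Hence $h_a$ is alternating on the fiber of $\cE$ at such a point. If $m=n$, its corank on that fiber is therefore even.

\subsection{The Hitchin fibration}

Let $\cA_d$ be the stack of non-singular pairs $(\cE,a)$ of rank $n$ with $d(\cE)=d$. The sheaf $Q=\cE^\sharp/\cE$ has length $2d$. Put $\Bun_{\U(n)}=\cA_0$.

Let $\cM_{d,e}\to\cA_d$ classify integral overlattices of colength $e$. Let $\wt\cM_d\to\cA_d$ classify chains $\cE\subset\cE_1\subset\dots\subset\cE_d$ of integral overlattices with steps of colength one. Both maps are projective, because an integral overlattice is determined by a subsheaf of $Q$.

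\begin{lemma}\label{lem:smooth}
The stacks $\cA_d$, $\cM_{d,e}$ and $\wt\cM_d$ are smooth of dimension $nd+\beta_n$. The map $\wt\cM_d\to(X')^d$ recording the supports of the steps is smooth. The forgetful maps $\wt\cM_d\to\cM_{d,e}$ are surjective.
\end{lemma}

\begin{proof}
Deformations of $(\cE,a)$ are governed by the two-term complex
\[
\nu_*\mathcal End(\cE)\to\mathcal Hom(\cN(\cE),\omega_X),\qquad u\mapsto\big(e\mapsto\Tr h_a(ue,e)\big).
\]
This map is surjective wherever $h_a$ is invertible, because $\cN(\cE)$ is a subbundle. So its cokernel is torsion and the second hypercohomology vanishes. Thus $\cA_d$ is smooth, and \eqref{eq:RR} gives its dimension. Next, $\cM_{d,e}$ is a relative Quot scheme of torsion quotients over $\cA_{d-e}$, smooth of relative dimension $ne$. The stack $\wt\cM_d$ is an iterated $\mathbf P^{n-1}$-bundle over $\cA_0\times(X')^d$.

For surjectivity it suffices to find an integral overlattice of colength one at any geometric point with $d>0$. Let $x'$ be in the support of $Q$. We need $v\in\cE^\sharp$ representing a nonzero element of the socle of $Q_{x'}$, with $a(v)$ regular. If $x'$ is unramified, then $h_a(v,v)$ is regular at $\sigma x'$, so any such $v$ will do. If $x'$ is ramified with uniformizer $\pi$, then $\Nm(\pi)a(v)=a(\pi v)$ is regular, so $a(v)$ has at most a simple pole. Its residue is a quadratic form on the socle. The socle has positive even dimension, so this form has a nontrivial zero.
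\end{proof}

Let $\cA_d^\circ$ be the open locus where the divisor of $\det h_a$ is multiplicity-free. This divisor then avoids the ramification points, and equals $\nu^*D$ for a reduced divisor $D$ of degree $d$. Over $\cA_d^\circ$ all the maps above are finite \'etale. The points of $\cM_{d,d}$ over a geometric point of $\cA_d^\circ$ are the $2^d$ ways of lifting the points of $D$ to $X'$.

\subsection{The support theorem}\label{ss:support}

Fix a smooth map $Y\to\cA_d$ from a connected affine $k$-scheme of finite type. Any given point of $\cA_d(k)$ lifts to a $k$-point of some such $Y$ \cite[Th\'eor\`eme 6.3]{LMB}. Let $Y^\circ$, $\pi_e\colon M_e\to Y$ and $\wt\pi\colon\wt M\to Y$ be the pullbacks of $\cA_d^\circ$, $\cM_{d,e}$ and $\wt\cM_d$.

Call a complex on $Y$ \emph{generic} if every simple constituent of its perverse cohomology has support meeting $Y^\circ$. This can be tested over $\bar k$, and is preserved by summands, shifts and cones.

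We will use the following fact twice:
\begin{equation}\label{eq:split}
\text{if $g\colon Z'\to Z$ is proper and surjective and $Z$ is smooth, then $\Ql$ is a summand of $Rg_*\Ql$.}
\end{equation}
Indeed, over each component of $Z$, the fundamental class of a generically finite multisection defines a retraction up to a nonzero scalar.

\begin{prop}\label{prop:support}
The complexes $R\pi_{e*}\Ql$ are generic. In particular $R\pi_{d*}\Ql[\dim Y]$ is the intermediate extension of its restriction to $Y^\circ$.
\end{prop}

\begin{proof}
By \eqref{eq:split} and Lemma \ref{lem:smooth}, it suffices to treat $R\wt\pi_*\Ql$ over $\bar k$. The map $g\colon\wt M\to Y\times(X')^d$ is proper, and its image is finite over $Y$. As $\wt M$ is smooth over $(X')^d$, the complex $Rg_*\Ql$ is locally acyclic over $(X')^d$. By the decomposition theorem it is a sum of shifted simple perverse sheaves, and each summand is again locally acyclic.

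A nonzero locally acyclic complex cannot vanish over a dense open subset of the base. So each summand is nonzero over the locus where the $2d$ points $x_i',\sigma x_i'$ are distinct. On the image of $g$, this locus is the preimage of $Y^\circ$. Hence each summand is an intermediate extension from that preimage. Finite pushforward commutes with intermediate extension, so $R\wt\pi_*\Ql$ is a semisimple complex with no summand supported outside $Y^\circ$.
\end{proof}

\subsection{The Hecke correspondence}

Put $\Hk=\cM_{1,1}$. It classifies a self-dual $\cF$ together with a subsheaf $\cF^\flat\subset\cF$ of colength one at a point $x'$. The next lemma is Kneser's neighbor construction in families.

\begin{lemma}\label{lem:neighbor}
The stack $\Hk$ has an involution $(\cF^\flat\subset\cF)\mapsto(\cF^\flat\subset\cF')$ over $\cA_1$, which sends $x'$ to $\sigma x'$. The line bundles $\cF/\cF^\flat$ and $\cF'/\cF^\flat$ on $\Hk$ are dual to each other.
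\end{lemma}

\begin{proof}
Work on a smooth chart of $\Hk$, and put $Q=(\cF^\flat)^\sharp/\cF^\flat$. The point $x'$ is unramified on a dense open subset. There, $Q$ is the sum of two isotropic lines supported at $x'$ and $\sigma x'$, and the form on $(\cF^\flat)^\sharp$ has a simple pole along $\nu(x')$. By normality the pole is at most simple everywhere.

Its residue is a quadratic form on the rank two vector bundle $Q$, and the associated bilinear form is perfect by Serre duality. The line $\cF/\cF^\flat$ is isotropic, so it has a unique isotropic complement, which is dual to it. The ideal of $\sigma x'$ kills this complement on a dense open subset, hence everywhere. Its preimage $\cF'$ is thus an integral overlattice of $\cF^\flat$. It is self-dual because $d(\cF')=0$.
\end{proof}

Both projections $\Hk\to\Bun_{\U(n)}$ are therefore smooth and projective of relative dimension $n$.

\section{Cycles on moduli spaces of shtukas}\label{s:cycles}

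\subsection{Shtukas and special cycles}

The stack $\Sht^r_{\U(n)}$ classifies chains
\[
\cF_0\supset\cF_{1/2}\subset\cF_1\supset\dots\supset\cF_{r-1/2}\subset\cF_r\cong{}^\tau\cF_0
\]
of $r$ steps as in Lemma \ref{lem:neighbor}, where the last map is an isometry. Frobenius has zero differential, so the tangent complex of $\Sht^r_{\U(n)}$ is the relative tangent bundle of the iterated Hecke stack over $\Bun_{\U(n)}$. Hence $\Sht^r_{\U(n)}$ is a smooth Deligne--Mumford stack of dimension $rn$.

Let $p_i\colon\Sht^r_{\U(n)}\to X'$ record the support $x_i'$ of $\cF_{i-1}/\cF_{i-1/2}$. Let $\ell_i$ be the line bundle $\cF_i/\cF_{i-1/2}$. For a vector bundle $\cK$ on $X'$ put
\begin{equation}\label{eq:taut}
\bc(\cK)=\prod_{i=1}^rc_{\rm top}(p_i^*\cK^\dagger\otimes\ell_i).
\end{equation}

\begin{lemma}\label{lem:odd}
If $r$ is odd, then $\Sht^r_{\U(n)}$ is empty.
\end{lemma}

\begin{proof}
We use Mumford's parity argument \cite{Mum}. At a geometric point of $\Hk$, the image of $H^0((\cF^\flat)^\sharp)$ in $Q$ is a line, by Riemann--Roch and Serre duality. It is isotropic by the residue theorem. So it is one of the two lines in Lemma \ref{lem:neighbor}, and $h^0(\cF)-h^0(\cF')=\pm1$. But $h^0({}^\tau\cF_0)=h^0(\cF_0)$.
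\end{proof}

Let $\cE$ have rank $m$. For $i\in\frac12\mathbf Z$, let $V_i$ be the derived vector bundle $R\Hom(\cE,\cF_i)$ over $\Sht^r_{\U(n)}$. Define $\cZ^r_\cE$ to be the derived zero locus of
\begin{equation}\label{eq:Phi}
\prod_{i=1}^rV_{i-1/2}\to\prod_{i=1}^rV_i,\qquad(t_1,\dots,t_r)\mapsto(t_i-t_{i+1})_i,\qquad t_{r+1}={}^\tau t_1 .
\end{equation}
For $r=0$ we use the map $t\mapsto t-{}^\tau t$ on $V_0$.

The pullback of the Hermitian form to $\cE$ is independent of $i$ and fixed by Frobenius. So $\cZ^r_\cE$ is the disjoint union of substacks $\cZ^r_\cE(a)$, indexed by the Hermitian forms $a$ over $k$.

The differential of \eqref{eq:Phi} is triangular. Hence the relative tangent complex of $\cZ^r_\cE$ over $\Sht^r_{\U(n)}$ is $O_\cE[-1]$, where $O_\cE$ is a vector bundle filtered by the $p_i^*\cE^\dagger\otimes\ell_i$. Thus $\cZ^r_\cE$ is quasi-smooth, and it is unramified over $\Sht^r_{\U(n)}$. We write $[\,\cdot\,]^{\vir}$ for its fundamental class \cite{Kha}. For \'etale $\nu$ and odd $p$, this is the class used in \cite{FHM}, by \cite[\S\S5--6]{FYZ2}. By construction
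\begin{equation}\label{eq:prod}
\cZ^r_{\cE\oplus\cD}=\cZ^r_\cE\times_{\Sht^r_{\U(n)}}\cZ^r_\cD
\end{equation}
as derived stacks.

\begin{lemma}\label{lem:basic}
The map $\cZ^r_\cE\to\Sht^r_{\U(n)}$ is finite, and \eqref{eq:decomp} holds.
\end{lemma}

\begin{proof}
The case $r=0$ is clear, so let $r\ge1$. Work over a quasi-compact open substack. The stack $\cZ^r_\cE$ is closed in $\cZ^r_{\cE(-D)}$ for effective $D$. So for finiteness we may assume that the $V_i$ are vector bundles. Then $V_{i\pm1/2}\subset V_i$ are subbundles. Introduce a parameter $\lambda\in\A^1$, and consider the equations
\begin{equation}\label{eq:lambda}
\lambda t_i-t_{i+1}=0\qquad(1\le i\le r).
\end{equation}
Locally they express $t_2,\dots,t_r$, and the $q^{\rm th}$ powers of the coordinates of $t_1$, as linear functions of $t_1$. So their solution space is finite over the product of the base with $\A^1$. Now take $\lambda=1$.

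At a geometric point, the kernel of $t_1$ is fixed by Frobenius. So it is a subbundle $\cK\subset\ker a$ defined over $k$. The locus $t|_\cK=0$ is the preimage of the zero section of $\cZ^r_\cK$, so it is open and closed. As injectivity is an open condition, the first formula in \eqref{eq:decomp} follows.

The locus $t|_\cK=0$ is the classical truncation of $\cZ^r_{\cE/\cK}$. Its two obstruction theories are related by the exact sequence $0\to O_{\cE/\cK}\to O_\cE\to O_\cK\to0$. By the excess intersection formula, the two virtual classes differ by $c_{\rm top}(O_\cK)=\bc(\cK)$.
\end{proof}

\subsection{Tautological classes as averages of special cycles}

\begin{prop}\label{prop:frob}
Let $Z$ be a quasi-compact open and closed substack of $\cZ^r_\cE$. Let $\cD$ be a line bundle of degree $-N$, and let $f\colon Z\times_{\Sht^r_{\U(n)}}\cZ^r_\cD\to Z$ be the projection. If $N$ is large enough, then
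\[
f_*[Z\times_{\Sht^r_{\U(n)}}\cZ^r_\cD]^{\vir}=q^{nN}\,\bc(\cD^\dagger)\cap[Z]^{\vir}
\]
in the Chow group of $Z$.
\end{prop}

\begin{proof}
Form the $V_i$ using $\cD$. For large $N$ they are vector bundles on $Z$. Their rank is $nN$ for integral $i$, and $nN-1$ otherwise. If $r=0$, then $f$ is finite \'etale of degree $q^{nN}$. So by Lemma \ref{lem:odd} we may assume that $r\ge2$ is even.

View the left sides of \eqref{eq:lambda} as a section of $B=\bigoplus_{i=1}^rV_i$ over $\A^1\times\prod V_{i-1/2}$. Apply its localized top Chern class to the pullback of $[Z]^{\vir}$. The zero locus is finite over $\A^1\times Z$, so we may push the result forward to $\A^1\times Z$. Its restrictions to $\lambda=1$ and $\lambda=0$ agree. The first is the left side of the proposition.

At $\lambda=0$ the section is, up to sign, the composite
\[
\textstyle\prod V_{i-1/2}\to B'=V_{3/2}\oplus\dots\oplus V_{r-1/2}\oplus{}^\tau V_{1/2}\subset B .
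\]
The first map is the relative Frobenius on the factor $V_{1/2}$, so it is finite flat of degree $q^{nN-1}$. Hence the restriction to $\lambda=0$ is $q^{nN-1}c_{\rm top}(B/B')\cap[Z]^{\vir}$.

By Lemma \ref{lem:neighbor}, $V_{i-1}/V_{i-1/2}=(p_i^*\cD\otimes\ell_i)^{-1}$. The bundle $B/B'$ is the sum of these line bundles for $i\ge2$ and the Frobenius pullback of the one for $i=1$. So $c_{\rm top}(B/B')=(-1)^rq\,\bc(\cD^\dagger)$.
\end{proof}

\subsection{Properness in corank one}

\begin{prop}\label{prop:proper}
If $\cE$ has rank $n-1$ and $a$ is non-singular, then $\cZ^r_\cE(a)$ is proper over $k$.
\end{prop}

\begin{proof}
We adapt the argument of \cite{FHM}. Let $\Delta$ be the divisor of $\det h_a$. Given a point of $\cZ^r_\cE(a)$, put
\[
\cD_i=\det\cF_i\otimes(\det\cE)^{-1}(-\Delta).
\]
Away from $\Delta$, and for integral $i$, this is canonically the orthogonal complement of $\cE$ in $\cF_i$. The inclusion extends to a map $\cD_i\to\cF_i$. Indeed, in local bases, the cross product $v$ of $e_1,\dots,e_{n-1}$ is orthogonal to $\cE$, and $\det(e_1,\dots,e_{n-1},v)$ is a unit times $\det h_a$.

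We obtain a line bundle $\cD_0$ of fixed degree, an isomorphism ${}^\tau\cD_0\cong\cD_0(\sum(\sigma x_i'-x_i'))$, and a fiberwise nonzero Frobenius-invariant form $\Nm\cD_0\to\omega_X$. Let $\mathcal P$ be the stack of such data. By Lang's theorem, the first two items are classified by a finite gerbe over a finite \'etale $(X')^r$-scheme. The choice of the form is finite over this, as in Lemma \ref{lem:basic}. So $\mathcal P$ is proper.

A lift of a point of $\mathcal P$ to $\cZ^r_\cE(a)$ consists of integral overlattices $\cF_i\supset\cE\oplus\cD_i$, for $i\in\frac12\mathbf Z$. Each inclusion must have determinant divisor $\Delta$, consecutive lattices must be related as in Lemma \ref{lem:neighbor}, and $\cF_r$ must equal ${}^\tau\cF_0$. These conditions are closed. So $\cZ^r_\cE(a)\to\mathcal P$ is projective.
\end{proof}

\subsection{The Lefschetz trace for non-singular terms}

We return to the chart $Y\to\cA_d$ of \S\ref{ss:support}.

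\begin{prop}\label{prop:trace}
There is a decomposition $R\pi_{d*}\Ql=\bigoplus_{i=0}^d\sK_i$ with the following properties.
\begin{enumerate}
\item If $y\in Y(k)$ has image $(\cE,a)$, then $\cZ^r_\cE(a)$ is proper, and
\[
\deg[\cZ^r_\cE(a)]^{\vir}=\sum_i(d-2i)^r\Tr(\Fr_y,\sK_i).
\]
\item If $y\in Y^\circ(k)$ and $\det h_a$ has divisor $\nu^*D$, then
\[
\sum_i\Tr(\Fr_y,\sK_i)T^i=\prod_{v\in D}(1+\eta(v)T^{\deg v}).
\]
The same holds over every finite extension of $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H\to Y$ classify chains $\cE\subset\cF^\flat\subset\cF$ of integral overlattices with $(\cF^\flat\subset\cF)\in\Hk$. It is smooth of dimension $\dim Y$, as in Lemma \ref{lem:smooth}. By Lemma \ref{lem:neighbor} it is a proper self-correspondence of $M_d$ over $Y$. Its fundamental class defines an endomorphism $\Gamma$ of $R\pi_{d*}\Ql$.

Over $Y^\circ$ everything is \'etale. The stalk is the tensor product, over the geometric points $x$ of $D$, of the spaces of functions on $\nu^{-1}(x)$. The operator $\Gamma$ is the sum of the involutions $\sigma$ of the factors. So it is semisimple, with eigenvalues $d-2i$. The $(d-2i)$-eigenspace is spanned by the tensors that are odd in exactly $i$ factors. By Proposition \ref{prop:support}, the eigenspace decomposition extends over $Y$. This defines $\sK_i$ and gives (2).

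Consider the derived stack of maps $\cE\to\cF$, where $\cE$ is a varying bundle of rank $n$ with $d(\cE)=d$ and $\cF\in\Bun_{\U(n)}$. Consider likewise the derived stack of maps $\cE\to\cF^\flat$ over $\Hk$. Both are quasi-smooth, of virtual dimension $nd+\beta_n$ by Riemann--Roch. Their injective loci have this classical dimension, so are classical. The pullbacks of these loci to $Y$ are $M_d$ and $H$.

The derived fixed points of Frobenius on a smooth stack form its discrete groupoid of $k$-points. Interchanging fiber products therefore identifies $\cZ^r_\cE(a)$ with the part over $y$ of the derived intersection of $H\times_{M_d}\dots\times_{M_d}H$ with the graph of Frobenius. This part is proper. Its virtual class is the refined intersection of the $r^{\rm th}$ convolution power of $[H]$ with that graph. By the Lefschetz formula \cite[Proposition A.12]{YZ}, the degree of this intersection is $\Tr(\Gamma^r\circ\Fr_y,R\pi_{d*}\Ql)$. This is (1).
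\end{proof}

\section{Eisenstein series and Siegel series}

\subsection{Siegel series}

Fix a place $v$ of $F$, with valuation ring $\cO$, uniformizer $\varpi$ and residue cardinality $q_v$. Let $\cO'$ be the integral closure of $\cO$ in $F'\otimes_FF_v$.

\begin{lemma}\label{lem:inverse}
Every class in $\Herm_m(F_v)/\Herm_m(\cO)$ has a representative $b^{-1}$ with $b\in\Herm_m(\cO)$. The same is true with $k$ replaced by $\bar k$.
\end{lemma}

\begin{proof}
The graph of $\xi$ meets $\cO'^m\oplus\cO'^m$ in a Lagrangian direct summand $L$. Let $\bar L$ be its reduction modulo the radical of $\cO'$, and let $J$ be the first projection of $\bar L$. If $v$ splits, the two components of $J$ have equal dimension, because $\bar L$ is free and Lagrangian.

There is a Hermitian pairing $\bar\xi$ on $J$, symmetric if $v$ ramifies, such that $\bar L=\{(x,y):x\in J,\ y|_J=\bar\xi x\}$. Choose $\alpha\in\Herm_m(\cO)$ with $\bar\xi+\alpha|_J$ non-degenerate. Then $(x,y)\mapsto y+\alpha x$ is injective on $\bar L$, so it is an isomorphism $L\to\cO'^m$. This says that $(\xi+\alpha)^{-1}$ exists and is integral.
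\end{proof}

Put $\delta(\xi)=v(\det b)$. The minors of $\xi$, of all sizes from $0$ to $m$, generate $\varpi^{-\delta(\xi)}\cO'$. So $\delta(\xi)$ depends only on the class of $\xi$. For a Hermitian form $a$ on $\cO'^m$ put
\[
S_v(a;T)=\sum_{\xi\in\Herm_m(F_v)/\Herm_m(\cO)}\psi(\operatorname{Res}_va(\xi))\,T^{\delta(\xi)},
\]
where residues are traced down to $k$. For a pair $(\cE,a)$ of any rank put
\[
S(\cE,a;T)=\prod_vS_v(a;\eta^n(v)T^{\deg v})=\sum_\xi\psi(\operatorname{Res}a(\xi))\,\eta^n(D_\xi)\,T^{\deg D_\xi}.
\]
Here $\xi$ runs over the polar parts $\cN(\cE)(\A_F)/\cN(\cE)(\widehat\cO)$, and $D_\xi=\sum_v\delta(\xi_v)v$. These series converge for small $T$. The subsheaf
\[
\cL_\xi=\{u\in\cE^\dagger:\xi u\in\cE\}
\]
has determinant $(\det\cE^\dagger)(-\nu^*D_\xi)$.

The proofs of the next two lemmas are local, so they apply over every finite extension of $k$.

\begin{lemma}\label{lem:zero}
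If $\cK\subset\ker a$ is a subbundle of rank $j$, then
\[
S(\cE,a;T)=C_{m,j}(T)\,S(\cE/\cK,a;q^{2j}T),
\]
where $C_{m,j}$ has constant term $1$ and depends only on $j$ and $m=\rk\cE$.
\end{lemma}

\begin{proof}
We may work locally, with $j=1$. Write $\wt\xi=\left(\begin{smallmatrix}\xi&u\\u^*&z\end{smallmatrix}\right)$, where $\xi=b^{-1}$ is as in Lemma \ref{lem:inverse}. After a signed permutation of coordinates, the graph of $\wt\xi$ is the graph of
\[
\begin{pmatrix}-b&bu\\u^*b&z-u^*bu\end{pmatrix}.
\]
The minors of this matrix are those of $\wt\xi$, multiplied by $\pm\det b$. So
\[
\delta(\wt\xi)=\delta(\xi)+\delta\left(\begin{smallmatrix}0&u'\\u'^*&z'\end{smallmatrix}\right),\qquad u'=bu,\quad z'=z-u^*bu.
\]
Since $du\,dz=q_v^{2\delta(\xi)}du'dz'$, the integral of $T^{\delta(\wt\xi)}$ over $(u,z)$ is $(q_v^2T)^{\delta(\xi)}$ times a series independent of $\xi$.
\end{proof}

\begin{lemma}\label{lem:generic}
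If $(\cE,a)\in\cA_d^\circ(k)$ and $\det h_a$ has divisor $\nu^*D$, then
\[
\sL_n(s)\,S(\cE,a;q^{-2s-n})=\prod_{v\in D}(1+\eta(v)q_v^{-2s}).
\]
\end{lemma}

\begin{proof}
Work at $v$, and trivialize $\omega_X$. Pairings then take values in the inverse different $\mathfrak d^{-1}$.

A self-dual lattice $\Lambda_N$ is determined by its rank $N$. If $v$ is unramified, it has an orthonormal basis. If $v$ is ramified with uniformizer $\pi$, it is a sum of hyperbolic planes. To see this, note that $\Tr(\pi\mathfrak d^{-1})=\cO$. So for any primitive $e$ there is $f\in\pi\Lambda_N$ with $\Tr h(e,f)=1$. The norm of $f$ lies in $\varpi\cO$, so the map
\begin{equation}\label{eq:hensel}
x\mapsto h(e+xf,e+xf)=h(e,e)+x+x^2h(f,f)
\end{equation}
is a measure-preserving bijection of $\cO$. Hence there is a primitive isotropic vector, and it lies in a hyperbolic plane.

Push forward the Haar probability measure on $\Lambda_N^m$ to the space of Hermitian forms on $\cO'^m$. Let $\Den_N(a)$ be the density of this measure. For a sum of hyperbolic planes, its Fourier transform at $\xi$ is $q_v^{-N\delta(\xi)}$. So $\Den_N(a)=S_v(a;q_v^{-N})$ for large even $N$. If $a_1$ is self-dual of rank $m_1$, then splitting off its image gives
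\[
\Den_N(a_1\oplus a_2)=\Den_N(a_1)\Den_{N-m_1}(a_2).
\]

Suppose $v$ is unramified, and put $\varepsilon=\eta(v)$ and $U=(\varepsilon q_v)^{-N}$. For $m=1$ and any $N$, the Fourier transform is the Gauss sum $U^{\delta(\xi)}$. So the density is $1-U$ at a unit, and $(1-U)(1+q_vU)$ at a uniformizer. Diagonalizing $a$, we find
\[
S_v(a;T)=(1+\varepsilon^{n-1}q_v^nT)^{\operatorname{ord}_vD}\prod_{i=0}^{n-1}(1-(\varepsilon q_v)^iT).
\]

Suppose $v$ is ramified, so that $a$ is self-dual at $v$. Primitive vectors have measure $1-q_v^{-N}$. Their norms are equidistributed, by the argument for \eqref{eq:hensel} applied in each class modulo $\pi$. Given a primitive isotropic $e$, the pair $(h(e,f),h(f,f))$ is equidistributed as $f$ varies, as one sees by translating $f$ by multiples of $e$. So a hyperbolic plane has density $1-q_v^{-N}$, and
\[
S_v(a;T)=\prod_{i=0}^{n/2-1}(1-q_v^{2i}T).
\]
Now substitute $T=\eta^n(v)q_v^{-2s-n}$ and multiply over $v$.
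\end{proof}

\subsection{Fourier coefficients}\label{ss:eis}

Let $H_m=\U(m,m)$ be the unitary group of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $P_m$ be its Siegel parabolic, and let $K_m\subset H_m(\A_F)$ be the stabilizer of the standard lattice. The proof of Lemma \ref{lem:inverse} shows that $K_m$ is locally transitive on Lagrangians, so $H_m(\A_F)=P_m(\A_F)K_m$. Let $E(g,s,\chi)_m$ be the Eisenstein series of the $K_m$-fixed section of the degenerate principal series $I_m(s,\chi)$ that has value $1$ at the identity.

An element $g$ determines a skew-Hermitian bundle $\cG$ of rank $2m$. For $\operatorname{Re}s\gg0$,
\[
E(g,s,\chi)_m=\sum_{\cL\subset\cG}\chi(\det\cL)\,q^{(s+\frac m2)\deg\cL},
\]
where $\cL$ runs over the Lagrangian subbundles. Skew-Hermitian extensions $0\to\cE\to\cG_\epsilon\to\cE^\dagger\to0$ are indexed by $\epsilon\in H^1(X,\cN(\cE))$. This group is Serre dual to the space of Hermitian forms on $\cE$. The coefficient $E_{(\cE,a)}(s,\chi)_m$ is the average over $\epsilon$ of $\psi(-\langle a,\epsilon\rangle)E(\cG_\epsilon,s,\chi)_m$.

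For $m=\rk\cE\le n$ define
\begin{equation}\label{eq:W}
W(\cE,a;s)=q^{\beta_n-\beta_m+ns\gamma-(s+n-m)\deg\cE}\,\sL_n(s)\,S(\cE,a;q^{-2s-n}).
\end{equation}

\begin{prop}\label{prop:unfold}
For $\operatorname{Re}s\gg0$,
\[
\wt E(\cE,a;s)=\sum_{\cK\subset\ker a}q^{s\deg\cK}\,W(\cE/\cK,a;s).
\]
The term indexed by $\cK$ is the contribution of the Lagrangians with $\cL\cap\cE=\cK$.
\end{prop}

\begin{proof}
Put $\cE'=\cE/\cK$, of rank $m'$. Such Lagrangians correspond to the Lagrangians of $\cK^\perp/\cK$ that are generically transverse to $\cE'$. Their sum depends only on the image of $\epsilon$ in $H^1(\cN(\cE'))$. So they contribute only when $\cK\subset\ker a$.

In that case they are the graphs of the rational sections of $\cN(\cE')$. The average over $\epsilon$ unfolds to an integral over $\xi\in\cN(\cE')(\A_F)$, in which $\cL/\cK\cong\cL_\xi$. The integral points have volume $q^{m'\deg\cE'-\beta_{m'}}$, by \eqref{eq:RR}. Also $\chi(\det\cE'^\dagger)=\chi(\det\cE')$, since $\chi$ is trivial on norms. So the contribution to $E_{(\cE,a)}(s+\frac{n-m}2,\chi)_m$ is
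\[
\chi(\det\cE)\,q^{(s+\frac n2)(\deg\cK-\deg\cE')+m'\deg\cE'-\beta_{m'}}\,S(\cE',a;q^{-2s-n}).
\]
Now multiply by the normalizing factor in \eqref{eq:norm}.
\end{proof}

Over a function field, Eisenstein series and intertwining operators are rational in $q^{-s}$, and satisfy the usual functional equation \cite{BL}. Hence $S(\cE,a;T)$ is rational when $a$ is non-singular and when $a=0$. By Lemma \ref{lem:zero} it is rational for every $a$.

\section{Geometrization of Siegel series}\label{s:geom}

\subsection{Statement of the result}

We keep the chart $Y\to\cA_d$ and the complexes $\sK_i$ of Proposition \ref{prop:trace}.

\begin{thm}\label{thm:geom}
If $y\in Y(k)$ has image $(\cE,a)$, then
\[
\sL_n(s)\,S(\cE,a;q^{-2s-n})=\sum_{i=0}^d\Tr(\Fr_y,\sK_i)\,q^{-2is}.
\]
\end{thm}

\begin{cor}\label{cor:ns}
If $\cE$ has rank $n$ and $a$ is non-singular, then $W(\cE,a;s)=\wt E(\cE,a;s)$ is an even entire function, and $\deg[\cZ^r_\cE(a)]^{\vir}=\partial^rW(\cE,a;s)$.
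\end{cor}

\begin{proof}
The theorem says that $W(\cE,a;s)=\sum_i\Tr(\Fr_y,\sK_i)q^{(d-2i)s}$. Apply Proposition \ref{prop:trace}(1). The odd derivatives vanish by Lemma \ref{lem:odd}.
\end{proof}

To prove the theorem we add $N$ null directions to $\cE$. By Lemma \ref{lem:zero}, this changes the Siegel series in a controlled way. For large $N$, the space of polar parts is approximated by a vector bundle, over which the exponential sum is easy to compute.

\subsection{Spaces of polar parts}

Fix $i,N\ge0$. Let $(\cE,a)$ be the universal pair over $Y$. Put $\cE^+=\cE\oplus\cO_{X'}^N$, with the form $a^+=a\oplus0$, and let $m=n+N$.

Let $\cB\to Y\times X_i$ be the vector bundle whose fiber at $D$ is $H^0(\cN(\cE^+)(D)/\cN(\cE^+))$. Let $\Xi\subset\cB$ be the locally closed subscheme on which the minors of a local lift of $\xi$ generate $\cO_{X'}(\nu^*D)$. Its geometric points are the pairs $(D,\xi)$ with $D=D_\xi$.

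\begin{lemma}\label{lem:Xi}
The scheme $\Xi$ is smooth over $Y$.
\end{lemma}

\begin{proof}
Take a point of $\Xi$ over an Artin local ring with residue field $\bar k$. Work formally at a point of $D$, and let $f$ be an equation for $D$. Apply Lemma \ref{lem:inverse} over the residue field. It lets us choose the lift $\xi$ so that $f\det\xi$ is a unit. By Cramer's rule, $b=\xi^{-1}$ is then a regular Hermitian matrix, and $\det b$ is an equation for $D$. We can lift $b$ along any thickening, and then $(\operatorname{div}\det b,b^{-1})$ lifts $(D,\xi)$.
\end{proof}

Let $\cV\to Y$ classify pairs $(\cE',\xi)$, where $\cE'\supset\cE^+$ is any overlattice of colength $i$, and $\xi\in H^0(\cN(\cE')/\cN(\cE^+))$. It is a vector bundle of rank $mi$ over a smooth projective $Y$-scheme of relative dimension $mi$.

Let $D$ be the norm of the divisor of $\cE'/\cE^+$. Cramer's rule gives $\cN(\cE')\subset\cN(\cE^+)(D)$. So we get a proper map $g\colon\cV\to\cB$. Put $\cV^\circ=g^{-1}(\Xi)$.

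\begin{lemma}\label{lem:V}
The subscheme $\cV^\circ$ is open in $\cV$. Its complement has codimension at least $m-i+1$ in each fiber over $Y$. The map $\cV^\circ\to\Xi$ is proper and surjective.
\end{lemma}

\begin{proof}
At a geometric point, $\xi$ induces a map $\bar\xi\colon\cE'^\dagger\to\cE'/\cE^+$, whose kernel lies in $\cL_\xi$. Comparing determinants gives $D_\xi\le D$. As $\cV$ is reduced, the closed conditions defining $\Xi$ hold on all of $\cV$. So $\cV^\circ$ is open.

Suppose $\bar\xi$ is surjective. As $\xi$ is Hermitian, every $u\in\cL_\xi$ then pairs integrally with $\cE^++\xi\cE'^\dagger=\cE'$. So $\cL_\xi=\ker\bar\xi$, and $D_\xi=D$.

If $\bar\xi$ is not surjective, it is killed by a nonzero map $\lambda$ from $\cE'/\cE^+$ to a skyscraper sheaf of length one. Up to scalars, such $\lambda$ form a family of dimension at most $i-1$. For each of them, the equation $\lambda\bar\xi=0$ says that one row of a Hermitian matrix vanishes at a point. This is $m$ independent linear conditions. The codimension bound follows.

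For surjectivity, take a geometric point $(D,\xi)$ of $\Xi$. The module $P=(\cE^+)^\dagger/\cL_\xi$ has length $2i$. The matrix $\xi$ gives it a perfect pairing, with values in rational functions modulo regular ones. Each self-pairing is represented by a function on $X$.

If such a function becomes regular after multiplication by the ideal of a single point of $X'$, it is already regular. So every simple submodule $I\subset P$ is isotropic. Passing to $I^\perp/I$ and repeating, we find a Lagrangian submodule of $P$. Its preimage is $\cE'^\dagger$, for an overlattice $\cE'$ of colength $i$ with $\xi\in\cN(\cE')$. The divisor attached to $\cE'$ has degree $i$ and is at least $D_\xi$, so it equals $D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geom}}

Let $\mathrm{AS}$ be the Artin--Schreier sheaf of the function $\operatorname{Res}a^+(\xi)$ on $\cB$. Let $\mathbb L$ be the rank one local system on $X_i$ with trace function $\eta^n$. It is trivial for even $n$. In all cases it is trivial on $\cV$, because $D$ is a norm there.

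Let $\sS_i^N$ be the direct image with compact supports of $\mathrm{AS}\otimes\mathbb L$ along $\Xi\to Y$. It is mixed of weight at most $0$. Its trace function is the coefficient of $T^i$ in $S(\cE^+,a^+;T)$.

\emph{Step 1: the direct image of $\mathrm{AS}$ with compact supports along $\cV\to Y$ is generic.} The function $\operatorname{Res}a^+(\xi)$ is linear in $\xi$. It vanishes identically exactly when $\cE'$ is integral for $a^+$. So, up to shift and twist, our complex is the direct image of the constant sheaf from the scheme of integral $\cE'$.

Stratify this scheme by the colength $e$ of $\cE$ in the projection of $\cE'$ along $\cO_{X'}^N$. Integrality depends only on this projection. By the standard stratification of the Quot scheme of a direct sum \cite{Bif}, each stratum is an affine space bundle over $M_e\times\mathrm{Quot}$. Here $\mathrm{Quot}$ classifies the overlattices of $\cO_{X'}^N$ of colength $i-e$. Step 1 now follows from Proposition \ref{prop:support}.

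\emph{Step 2: the non-generic constituents of $\sS_i^N$ have weight at most $4Ni-2N+C$, with $C$ independent of $N$.} By \eqref{eq:split} and Lemmas \ref{lem:Xi} and \ref{lem:V}, the complex $\sS_i^N$ is geometrically a summand of the direct image of $\mathrm{AS}$ from $\cV^\circ$. The fibers of $\cV\smallsetminus\cV^\circ$ over $Y$ have dimension at most $2mi-(m-i+1)$. By excision and Step 1, the perverse cohomology sheaf ${}^pH^l\sS_i^N$ is therefore generic for
\[
l>4mi-2m+2i+\dim Y .
\]
Since ${}^pH^l\sS_i^N$ has weights at most $l$, Step 2 follows.

\emph{Step 3: the class of $\sS_i^0$ is a linear combination of generic sheaves.} Let $\bar K$ be the Grothendieck group of mixed perverse sheaves on $Y$, modulo the generic ones. It is free on the non-generic simple objects, and graded by weight.

A class in the Grothendieck group is determined by its trace functions over all finite extensions of $k$ \cite[Th\'eor\`eme 1.1.2]{Lau}. The series $C_{m,N}(T)$ of Lemma \ref{lem:zero} is a ratio of Siegel series of zero forms. So its coefficients are Frobenius traces on virtual mixed Galois modules. Lemma \ref{lem:zero} thus gives
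\[
[\sS_i^N]=[\sS_i^0(-2Ni)]+\sum_{i'<i}c_{i'}\,[\sS_{i'}^0],
\]
with coefficients $c_{i'}$ pulled back from $\operatorname{Spec}k$. By induction on $i$, the sum vanishes in $\bar K$. By Step 2, the image of $[\sS_i^0]$ in $\bar K$ then has weights at most $C-2N$. Since $N$ is arbitrary, this image is zero.

\emph{Step 4: comparison.} The coefficients of $\sL_n(s)$, as a series in $q^{-2s}$, are also traces on virtual Galois modules. So on each side of Theorem \ref{thm:geom}, the coefficient of $q^{-2is}$ is the trace function of a linear combination of generic simple perverse sheaves. By Proposition \ref{prop:trace}(2) and Lemma \ref{lem:generic}, the two combinations have the same class on $Y^\circ$. Distinct generic simple sheaves restrict to distinct simple sheaves on $Y^\circ$. So the combinations are equal. \qed

\section{Singular Fourier coefficients}

\subsection{Averaging over one more vector}

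Call a pair $(\cE,a)$ of rank $m$ \emph{admissible} if $a$ has corank at most $n-m$.

\begin{prop}\label{prop:avg}
Let $(\cE,a)$ be admissible of rank $m$, with $\kappa=n-m\ge1$. There are rational functions $A_0,A_1,A_2$ of $q^{-s}$ such that, for every line bundle $\cD$ of degree $-N\ll0$,
\begin{multline}\label{eq:avg}
q^{-nN}\sum_{\wt a\ \mathrm{admissible}}W(\cE\oplus\cD,\wt a;s)\\
=q^{sN}W(\cE,a;s)+q^{(s-\kappa)N}A_0+q^{(1-\kappa-s)N}A_1+q^{(-\kappa-s)N}A_2 .
\end{multline}
Here $\wt a$ runs over forms extending $a$. If $\kappa=1$, then $A_1=W(\cE,a;-s)$.
\end{prop}

\begin{proof}
Take $\operatorname{Re}s\gg0$. In this proof a \emph{constant} is a function of $s$ independent of $\cD$.

\emph{Step 1: a symmetry.} For any line bundle $\cD$ put
\[
R(\cD)=\sum_{\wt a}\ \sum_{\substack{\cK\subset\ker\wt a\\ \cK\cap\cE=0}}q^{s\deg\cK}\,W((\cE\oplus\cD)/\cK,\wt a;s),
\]
where $\wt a$ runs over all extensions of $a$. Apply Proposition \ref{prop:unfold} and Fourier inversion. They show that $\chi(\cD)q^{\frac n2\deg\cD}R(\cD)$ is a constant times the $a^{\rm th}$ Fourier coefficient of the function
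\[
\epsilon\mapsto\sum_{\substack{\cL\subset\cG_\epsilon\oplus\cD\oplus\cD^\dagger\\ \cL\cap\cE=0}}\chi(\det\cL)\,q^{(s+\frac n2)\deg\cL}
\]
on $H^1(\cN(\cE))$. This function is unchanged if we exchange $\cD$ and $\cD^\dagger$. Hence
\begin{equation}\label{eq:sym}
q^{-nN}R(\cD)=R(\cD^\dagger).
\end{equation}

\emph{Step 2: the left side.} A nonzero $\cK$ in $R(\cD)$ is the graph of a rational map $\phi\colon\cD\dashrightarrow\cE$ for which $\cE_\phi=\cE+\phi(\cD)$ is integral. If $e(\phi)$ is the colength of $\cE$ in $\cE_\phi$, the corresponding term is
\[
q^{s(\deg\cD-e(\phi))}\,W(\cE_\phi,a;s).
\]
It depends only on the polar part of $\phi$. For large $N$, each polar part is attained by exactly $q^{mN-d(\cE)}$ maps. So these terms contribute a constant times $q^{(-\kappa-s)N}$ to the left side of \eqref{eq:sym}.

\emph{Step 3: the right side.} For large $N$, the only extension of $a$ to $\cE\oplus\cD^\dagger$ is $a\oplus0$. By \eqref{eq:W} and Lemma \ref{lem:zero}, the term $\cK=0$ is a constant times $q^{(1-\kappa-s)N}$.

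The other terms are indexed by the rational maps $\phi\colon\cD^\dagger\dashrightarrow\ker a$. For these, $\cE_\phi$ and $\cE$ have the same Siegel series. Their sum is therefore
\[
q^{sN}W(\cE,a;s)\sum_\phi y^{e(\phi)},\qquad y=q^{-2s-\kappa}.
\]
The map $\phi=0$ gives the main term of \eqref{eq:avg}.

For the rest, let $Z(y)$ be the zeta function of $X'$. Counting pairs consisting of $\phi\ne0$ and a line bundle $\cM\subset\cD^\dagger$ on which $\phi$ is regular, we find
\[
Z(y)\sum_{\phi\ne0}y^{e(\phi)}=\sum_{\cM\in\operatorname{Pic}(X')}y^{N-\deg\cM}\,\frac{(\#\Hom(\cM,\ker a)-1)(\#\Hom(\cM,\cD^\dagger)-1)}{\#\operatorname{Aut}\cM}.
\]
The first factor in the numerator vanishes when $\deg\cM$ is large. So for large $N$ we may replace the second by $q^{N-\deg\cM-\gamma}-1$. Thus the nonzero $\phi$ contribute constants times $q^{(1-\kappa-s)N}$ and $q^{(-\kappa-s)N}$.

This proves \eqref{eq:avg} for the sum over \emph{all} $\wt a$, with $A_0=0$. In particular, for small $T$,
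\begin{equation}\label{eq:span}
\sum_{\wt a}S(\cE\oplus\cD,\wt a;T)\ \text{ is a combination of }\ q^{(m+1)N},\ (q^{2m+2}T)^N,\ (q^{2m+1}T)^N
\end{equation}
with coefficients independent of $\cD$.

\emph{Step 4: removing the inadmissible forms.} Let $j\le\kappa$ be the corank of $a$, and put $\cE^\flat=\cE/\ker a$. An extension has corank $j-1$, $j$ or $j+1$. So if $j\le\kappa-2$, every extension is admissible.

If $j=\kappa-1$, the inadmissible forms are those of corank $j+1$. They are the pullbacks of $a$ along the rational maps $\phi\colon\cD\dashrightarrow\cE^\flat$ with $\cE^\flat_\phi$ integral. By Lemma \ref{lem:zero}, their Siegel series depend only on the polar part of $\phi$. As in Step 2, the sum of these series is a constant times $q^{(m-j)N}$.

If $j=\kappa$, the inadmissible forms are those that descend to $\cE^\flat\oplus\cD$. Use Lemma \ref{lem:zero}, and then apply \eqref{eq:span} to $\cE^\flat$ at $q^{2j}T$. The sum of their Siegel series is a combination of $q^{(m-j+1)N}$, $(q^{2m+2}T)^N$ and $(q^{2m+1}T)^N$.

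In both cases the only new exponential is $q^{(m+1-\kappa)N}$. By \eqref{eq:W}, it contributes a constant times $q^{(s-\kappa)N}$. This proves \eqref{eq:avg}.

Solving for the $A_i$ from several values of $N$ shows that they are rational. If $\kappa=1$, the left side of \eqref{eq:avg} is even in $s$, by Corollary \ref{cor:ns}. Comparing coefficients of $q^{-sN}$ gives $A_1=W(\cE,a;-s)$.
\end{proof}

\subsection{Summing over the kernel}

Let $\cV$ be a vector bundle of rank $j+\kappa$ on $X'$. Put
\[
G_{j,\kappa}(\cV;x)=\sum_{\mathcal J\subset\cV}q^{x\deg\mathcal J},
\]
summed over subbundles of rank $j$. This is a degenerate Eisenstein series on $\GL_{j+\kappa}$. Over $\mathbf Q$, the poles of such series were determined by Hanzer--Mui\'c \cite{HM}. We need only the following statement.

\begin{lemma}\label{lem:GL}
If $j\le\kappa$, then $G_{j,\kappa}(\cV;x)$ is holomorphic at $x=\kappa$. It vanishes there if $j=\kappa>0$.
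\end{lemma}

\begin{proof}
We induct on $j+\kappa$, the case $j=0$ being trivial. The series is an iterated residue of a Borel Eisenstein series. So its leading Laurent coefficient at any point has cuspidal support on the Borel subgroup, and has a nonzero Borel constant term \cite[I.3.7]{MW}. It therefore suffices to prove the claims for the constant term along one standard parabolic.

Average over the extensions $0\to\cL\to\cV\to\cV'\to0$, where $\cL$ is a line bundle. Separate the $\mathcal J$ containing $\cL$ from the others. With $\zeta=\zeta_{F'}$, the result is $f_1(x)+f_2(x)$, where
\[
f_1(x)=q^{x\deg\cL}G_{j-1,\kappa}(\cV';x),\qquad
f_2(x)=q^{j(\deg\cL-\gamma)}\frac{\zeta(x-j)}{\zeta(x)}\,G_{j,\kappa-1}(\cV';x-1).
\]
By induction $f_1$ is holomorphic at $\kappa$. If $j<\kappa$, so is $f_2$. Indeed $\zeta(x-j)$ has a pole there only if $j=\kappa-1$, and then the last factor vanishes.

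If $j=\kappa$, we use the functional equation
\[
G_{j,j}(\cV;x)=c(x)\,q^{(x-j)\deg\cV}G_{j,j}(\cV;2j-x),\qquad c(x)=\prod_{i=0}^{j-1}\frac{\zeta^*(x-j-i)}{\zeta^*(x-i)},
\]
where $\zeta^*(x)=q^{\gamma x}\zeta(x)=\zeta^*(1-x)$. The residues of $\zeta^*$ at $0$ and $1$ are opposite, so $c(j)=-1$. Comparing the dependence on $\deg\cL$ gives $f_2(x)=c(x)q^{(x-j)\deg\cV}f_1(2j-x)$. Hence $f_1+f_2$ is holomorphic and vanishes at $x=j$.
\end{proof}

Now let $\cE$ have rank $n$ and let $a$ have corank $c$. Let $\wt E_\kappa(s)$ be the sum of the terms with $\rk\cK=\kappa$ in Proposition \ref{prop:unfold}. By Lemma \ref{lem:zero}, the Siegel series of $\cE/\cK$ depends only on $\kappa$. So there is a rational function $B_\kappa(s)$ with
\begin{equation}\label{eq:B}
q^{s\deg\cK}W(\cE/\cK,a;s)=B_\kappa(s)\,q^{(\kappa+2s)\deg\cK}.
\end{equation}
Thus $\wt E_\kappa(s)=B_\kappa(s)G_\kappa(\kappa+2s)$, where
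\[
G_\kappa(x)=\sum_{\rk\cK=\kappa}q^{x\deg\cK}=q^{x\deg\ker a}\,G_{c-\kappa,\kappa}((\ker a)^\dagger;x).
\]

\begin{lemma}\label{lem:FE}
We have $\wt E_\kappa(-s)=\wt E_{c-\kappa}(s)$.
\end{lemma}

\begin{proof}
The intertwining operator sends the spherical line in $I_n(s,\chi)$ to the one in $I_n(-s,\chi)$. So $\wt E(\cE,a;s)$ and $\wt E(\cE,a;-s)$ differ by a factor independent of $(\cE,a)$. The non-singular coefficients are nonzero, and they are even by Corollary \ref{cor:ns}. So the factor is $1$.

Now replace $\cE$ by $\cE+(\ker a)(D)$, for an effective divisor $D$ of degree $e$. This adds $ce$ to $\deg\cE$ and $\kappa e$ to $\deg\cK$. By \eqref{eq:W}, it multiplies $\wt E_\kappa(s)$ by
\[
q^{e((2\kappa-c)s-\kappa(c-\kappa))}.
\]
These are linearly independent functions of $e$. Comparing their coefficients in $\wt E(s)=\wt E(-s)$ proves the lemma.
\end{proof}

\section{The main results}\label{s:main}

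\subsection{Intersection with the tautological classes}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
We use induction on $\kappa=n-m$ for both parts.

(1) Every extension of an inadmissible pair is inadmissible. An inadmissible pair of rank $n$ has empty injective locus. So inadmissible pairs have volume zero.

Let $(\cE,a)$ be admissible. If $\kappa=1$, take the identity \eqref{eq:avg}. If $\kappa\ge2$, add \eqref{eq:avg} to the same identity with $s$ replaced by $-s$. By Corollary \ref{cor:ns}, or by induction, the left side is holomorphic at $0$, and $\partial^r$ sends it to
\[
q^{-nN}\sum_{\wt a}\vol^r_{\cE\oplus\cD,\wt a}(0).
\]
The right side is $q^{sN}W(\cE,a;s)+q^{-sN}W(\cE,a;-s)$ plus an error. Each Laurent coefficient of the error at $s=0$ is bounded by $q^{-N}$ times a polynomial in $N$.

The Laurent coefficients of the main term are polynomials in $N$. Those of negative order tend to $0$, so they vanish identically. The coefficient of $s^r$ gives the stated formula.

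(2) We have
\[
c_{\rm top}(p_i^*\cK^\dagger\otimes\ell_i)=c_1(\ell_i)^\kappa+p_i^*c_1(\cK^\dagger)\,c_1(\ell_i)^{\kappa-1},
\]
and divisor classes of degree zero on $X'$ are torsion. So the degree in question is $P(\deg\cK)$ for a polynomial $P$.

Apply Proposition \ref{prop:frob} to $Z=\cZ^r_\cE(a)^\circ$, multiply by $\bc(\cO_{X'}^{\kappa-1})$, and take degrees. The right side becomes $q^{nN}P(N)$. By \eqref{eq:prod} and \eqref{eq:decomp}, the left side is a sum over proper pieces of two kinds.

The pieces $\cZ^r_{\cE\oplus\cD}(\wt a)^\circ$ contribute $\sum_{\wt a}\vol^r_{\cE\oplus\cD,\wt a}(0)$. This holds by definition if $\kappa=1$, and by induction otherwise.

The other pieces are the $\cZ^r_{\cE_\phi}(a)^\circ$, for rational maps $\phi\colon\cD\dashrightarrow\cE$. They carry the tautological class of a bundle of degree $-N-e(\phi)$. As $Z$ is of finite type, the degrees of subsheaves of $\cF_0$ are bounded above on $Z$. So only finitely many overlattices $\cE_\phi$ give nonempty pieces, independently of $N$. Each arises from $O(q^{mN})$ maps $\phi$. These pieces therefore contribute $O(N^rq^{mN})$.

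Dividing by $q^{nN}$ gives $P(N)=\vol^r_{\cE,a}(N)+o(1)$. So the two polynomials are equal.
\end{proof}

\subsection{The formula in every corank}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Corank zero is Proposition \ref{prop:trace} and Corollary \ref{cor:ns}. So let $a$ have corank $c\ge1$.

(1) If $c=1$, the only nonempty piece in \eqref{eq:decomp} has $\cK=\ker a$. It is proper by Proposition \ref{prop:proper}.

(3) The pair $(\cE/\cK,a)$ is admissible exactly when $\kappa=\rk\cK$ is at least $c/2$. Fix such a $\kappa$. By Theorem \ref{thm:vol}(1) and \eqref{eq:B}, the terms of rank $\kappa$ in \eqref{eq:reg} sum, for $\operatorname{Re}z\gg0$, to
\[
\epsilon_\kappa\,\partial^r\big(B_\kappa(s)G_\kappa(\kappa+z+2s)+B_\kappa(-s)G_\kappa(\kappa+z-2s)\big),
\]
where $\epsilon_\kappa$ is the common value of the $\epsilon_\cK$. This is a finite linear combination of derivatives of $G_\kappa$ at $\kappa+z$.

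By Lemma \ref{lem:GL} it is holomorphic at $z=0$. Its value there is $r!/(\log q)^r$ times the coefficient of $s^r$ in $\epsilon_\kappa(\wt E_\kappa(s)+\wt E_\kappa(-s))$. The same argument, applied to the coefficients of negative order, shows that this last function is holomorphic at $s=0$. By Lemma \ref{lem:FE},
\[
\sum_{\kappa\ge c/2}\epsilon_\kappa\big(\wt E_\kappa(s)+\wt E_\kappa(-s)\big)=\sum_{\kappa=0}^c\wt E_\kappa(s)=\wt E(\cE,a;s).
\]

(2) If $\cZ^r_\cE(a)$ is proper, then all the pieces in \eqref{eq:decomp} are proper, and almost all are empty. By Theorem \ref{thm:vol}(2), its degree is the finite sum $\sum_\cK\vol^r_{\cE/\cK,a}(\deg\cK)$. By (3), it remains to show that the terms with $2\rk\cK=c$ vanish.

If $c$ is even, there are infinitely many such $\cK$, so one of them gives an empty piece. Its volume polynomial is zero, by Theorem \ref{thm:vol}(2). By \eqref{eq:B} and Theorem \ref{thm:vol}(1), the volume polynomials for subbundles of the same rank are scalar multiples of translates of one another. So they are all zero.
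\end{proof}

\subsection{Generalization with level structure}\label{ss:level}

In this subsection $p\ne2$. We model a shtuka space with level structure by a special cycle in a larger space without level structure. The same device is used for orthogonal Shimura varieties, for example in \cite{HMP}.

Fix a non-singular pair $(\cE_1,a_1)$ of rank $n_1<n$, with generic fiber $V_1$. Put $n_2=n-n_1$ and $Q_1=\cE_1^\sharp/\cE_1$. Let $\cE_2$ be a vector bundle of rank $n_2$, let $a_2$ be any Hermitian form on its generic fiber, and let $\mu\colon\cE_2\to Q_1$ be a homomorphism. Put
\[
\cE_\mu=\{(e_1,e_2)\in\cE_1^\sharp\oplus\cE_2:e_1\equiv\mu(e_2)\}.
\]
Let $\mathfrak m$ be the M\"obius function of the finite poset of integral overlattices $\cE_1'\supset\cE_1$. Define
\begin{equation}\label{eq:level}
[\cZ^r_{\cE_2}(a_2,\mu)]=\sum_{\cE_1'}\mathfrak m(\cE_1,\cE_1')\,[\cZ^r_{\cE_\mu+\cE_1'}(a_1\oplus a_2)]^{\vir},
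\end{equation}
omitting the terms on which the form is not integral. This is a $0$-cycle class over $\cZ^r_{\cE_1}(a_1)$. We define its regularized degree by linearity.

To interpret this class, restrict to legs away from the support of $Q_1$. The saturation of $\cE_1$ in $\cF_0$ is then fixed by Frobenius, so it is one of the $\cE_1'$. The bundles $O_{\cE_\mu+\cE_1'}$ all agree there, so the stacks in \eqref{eq:level} are open and closed in $\cZ^r_{\cE_\mu}(a_1\oplus a_2)$. Hence \eqref{eq:level} restricts to the virtual class of the locus where $\cE_1$ is saturated.

On that locus, the complements $\cF_i'=\cE_1^\perp$ form a Hermitian shtuka of rank $n_2$ with a level structure, namely an anti-isometry $\cF_i'^\sharp/\cF_i'\cong Q_1$. The cycle classifies the maps $\cE_2\to\cF_i'^\sharp$ that induce $a_2$ and reduce to $\mu$.

For example, let $(\cV,h)$ be any non-singular pair, and take $(\cE_1,a_1)=(\cV,-h)$ and $n=2\rk\cV$. The level is then the group of local isometries of $\cV$ that act trivially on $\cV^\sharp/\cV$. There is no parity condition on $\rk\cV$.

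Fix a Hecke character $\chi_1$ of $F'$ restricting to $\eta^{n_1}$, and put $\chi_2=\chi\chi_1^{-1}$. An element $\alpha\in\GL_{n_2}(\A_{F'})$ determines a Levi element $m(\alpha)\in H_{n_2}(\A_F)$. It also determines a bundle $\cE_2$ with a generic basis and an adelic basis. The adelic basis turns each $\mu\in H^0(Q_1)^{n_2}$ into a map $\cE_2\to Q_1$.

\begin{thm}\label{thm:level}
For each $\mu\in H^0(Q_1)^{n_2}$, let $\Phi_\mu(s)\in I_{n_2}(s,\chi_2)$ be the section \eqref{eq:section}. Then for all $r$, $\alpha$ and $a_2$,
\[
\widehat{\deg}\,[\cZ^r_{\cE_2}(a_2,\mu)]=\frac{q^{-\frac{n_2}2\deg\cE_2}}{\chi_2(\det\alpha)}\,\partial^rE_{a_2}\big(m(\alpha),\Phi_\mu(s)\big).
\]
\end{thm}

\begin{proof}
Let $U\subset H_n$ be the unipotent radical of the stabilizer of $V_1$. Let $\omega$ be the Weil representation of $U(\A_F)\rtimes H_{n_2}(\A_F)$ attached to $(a_1,\chi_1)$. It acts on Schwartz functions $\phi$ on $V_1(\A_F)^{n_2}$, which have theta series $\theta_\phi$. For an automorphic form $f$ on $H_n$ put
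\[
f^\phi(g)=\int_{U(F)\backslash U(\A_F)}f(ug)\,\overline{\theta_\phi(ug)}\,du .
\]

We recall a computation of Ikeda \cite{Ike}. Let $w$ be the Weyl element exchanging $V_1$ with its dual, and put $U_0=U\cap w^{-1}P_nw$. If $f$ is the Eisenstein series of $\Phi\in I_n(s,\chi)$, with $\operatorname{Re}s\gg0$, then $f^\phi$ is the Eisenstein series of the section
\[
\Phi^\phi(g)=\int_{U_0(\A_F)\backslash U(\A_F)}\Phi(wug)\,\overline{\omega(ug)\phi(0)}\,du
\]
of $I_{n_2}(s,\chi_2)$. Indeed, Lagrangians meeting $V_1$ contribute nothing, because $a_1$ is non-singular. The others form a single orbit under $U\rtimes H_{n_2}$, with stabilizer $U_0\rtimes P_{n_2}$.

Unfolding $\theta_\phi$ instead gives
\[
f^\phi_{a_2}(m(\alpha))=\frac{q^{-\frac{n_1}2\deg\cE_2}}{\chi_1(\det\alpha)}\int_{V_1(\A_F)^{n_2}}f_{a_1\oplus a_2}\Big(m\begin{pmatrix}1&\lambda\\0&\alpha\end{pmatrix}\Big)\,\overline{\phi(\lambda)}\,d\lambda .
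\]

For each $\cE_1'$, let $\Phi_{\cE_1'}(s)$ be the right translate of the spherical section by an element of $\GL(V_1)(\A_F)$ representing $\cE_1'$. Let $\phi_{\mu,\cE_1'}$ be the characteristic function of $\mu+(\widehat{\cE_1'})^{n_2}$, divided by its volume. For these choices the last integrand is constant on its support, and the integral equals
\[
E_{(\cE_\mu+\cE_1',\,a_1\oplus a_2)}(s,\chi)_n .
\]
This is zero when the form is not integral. Finally put
\begin{equation}\label{eq:section}
\Phi_\mu(s)=q^{\beta_n+ns\gamma}\sL_n(s)\sum_{\cE_1'}\mathfrak m(\cE_1,\cE_1')\,\frac{q^{-\frac n2\deg\cE_1'}}{\chi(\det\cE_1')}\,\Phi_{\cE_1'}(s)^{\phi_{\mu,\cE_1'}} .
\end{equation}
By \eqref{eq:norm},
\[
\frac{q^{-\frac{n_2}2\deg\cE_2}}{\chi_2(\det\alpha)}\,E_{a_2}\big(m(\alpha),\Phi_\mu(s)\big)=\sum_{\cE_1'}\mathfrak m(\cE_1,\cE_1')\,\wt E(\cE_\mu+\cE_1',a_1\oplus a_2;s).
\]
Continue to $s=0$ and apply Theorem \ref{thm:main}(3) to each term.
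\end{proof}

\begin{thebibliography}{FYZ3}

\bibitem[BL]{BL} J. Bernstein and E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024); arXiv:1911.02342.

\bibitem[Bif]{Bif} E. Bifet, \emph{Sur les points fixes du sch\'ema $\mathrm{Quot}_{\cO_X^r/X/k}$ sous l'action du tore $\mathbf G_{m,k}^r$}, C. R. Acad. Sci. Paris 309 (1989).

\bibitem[Che]{Chen} R. C. Chen, \emph{Co-rank 1 arithmetic Siegel--Weil I--IV}, arXiv:2405.01426 and sequels.

\bibitem[CZ]{CZ} R. C. Chen and B. Zhu, \emph{Arithmetic Siegel--Weil formula on the product of modular curves}, arXiv:2610.20575.

\bibitem[FHM]{FHM} T. Feng, B. Howard and M. Mkrtchyan, \emph{Higher Siegel--Weil formula for unitary groups II: corank one terms}, arXiv:2507.13473.

\bibitem[FYZ1]{FYZ1} T. Feng, Z. Yun and W. Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. 235 (2024), 569--668.

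\bibitem[FYZ2]{FYZ2} T. Feng, Z. Yun and W. Zhang, \emph{Higher theta series for unitary groups over function fields}, arXiv:2110.07001.

\bibitem[FYZ3]{FYZ3} T. Feng, Z. Yun and W. Zhang, \emph{Arithmetic volumes of moduli stacks of Shtukas}, arXiv:2601.18557.

\bibitem[HM]{HM} M. Hanzer and G. Mui\'c, \emph{On the images and poles of degenerate Eisenstein series for $\GL(n,\A_{\mathbf Q})$ and $\GL(n,\mathbf R)$}, Amer. J. Math. 137 (2015).

\bibitem[HMP]{HMP} B. Howard and K. Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque 421 (2020).

\bibitem[Ike]{Ike} T. Ikeda, \emph{On the theory of Jacobi forms and Fourier--Jacobi coefficients of Eisenstein series}, J. Math. Kyoto Univ. 34 (1994), 615--636.

\bibitem[Kha]{Kha} A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

\bibitem[KR]{KR} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties II: global theory}, J. Reine Angew. Math. 697 (2014).

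\bibitem[Lau]{Lau} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[LMB]{LMB} G. Laumon and L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[LL]{LL} C. Li and Y. Liu, \emph{Chow groups and $L$-derivatives of automorphic motives for unitary groups, II}, Forum Math. Pi 10 (2022), e5.

\bibitem[LZ]{LZ} C. Li and W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).

\bibitem[Mkr]{Mkr} M. Mkrtchyan, \emph{Higher Siegel--Weil formulae over function fields}, Ph.D. thesis, MIT.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[Mum]{Mum} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).

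\bibitem[YZ]{YZ} Z. Yun and W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. 186 (2017).

\end{thebibliography}

\end{document}
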